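\documentclass[12pt]{article}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[lined,ruled]{algorithm2e}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumptions}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\maj}{\operatorname{maj}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\title{Limits of Parallel Markov Chain Monte Carlo\\ via Universal Ising Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Gibbs sampler that mixes in $O(n\log n)$ steps updates each of its $n$ variables only about $\log n$ times, so one might expect enough cores to make it almost instantaneous. We show that such samplers are as powerful as arbitrary polynomial-time algorithms, even for Ising models. Any efficiently computable, rapidly mixing Metropolis chain, and any polynomial-time sampler, can be compiled into an Ising model whose Gibbs sampler mixes in $O(n\log n)$ steps from every start. The model reproduces the original distribution and, up to a known factor, its normalizing constant. Estimating means under these models is therefore complete for randomized polynomial time: it can be done in polylogarithmic parallel time if and only if every problem in that class can. We also show that a perfect partition of the state space does not make a bimodal target tractable. Under a standard cryptographic assumption, an Ising model can be hard to sample even when one given spin splits it into two parts that both mix in $O(n\log n)$ steps.
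\end{abstract}

\tableofcontents

\section{INTRODUCTION}

Independent copies of a Markov chain reduce the variance of a Markov chain Monte Carlo (MCMC) estimate, but every copy pays for the whole burn-in. Much work has gone into schemes that do better than this naive use of many cores. \citet{BPS16} propose to cut the state space into parts on which the chain mixes quickly, run one chain in each part, and combine the results using estimated weights. Two questions lie behind this and related proposals. If a chain mixes very quickly, can its output be produced in very little parallel time? If it mixes very quickly on each part of a known partition, can the whole target be sampled efficiently?

Earlier work on these questions falls into three groups: (i) \textit{parallel simulation}, (ii) \textit{recombination of modes} and (iii) \textit{lower bounds}. In the first group, prefetching applies to any Metropolis chain and gains a factor logarithmic in the number of cores \citep{Bro06}. Far larger gains are known when the interactions are limited in strength \citep{FHY21,LY22,Lee24,CLYZ25,ADH26}. In particular, \citet{LY22} ask whether single-site dynamics can be simulated faithfully and efficiently in parallel. They turn $O(n\log n)$ mixing into polylogarithmic parallel time whenever the Dobrushin influence matrix has bounded norm.

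In the second group, \citet{KLV25} show that a chain with few slow eigenvalues mixes quickly when started from samples of the whole target, which already carry the correct weights. \citet{LS25} need only a starting point for each mode, but assume good mixing along a path of tilted targets. The classical reduction from counting to sampling likewise needs a sampler for a whole family of instances \citep{JVV86}.

In the third group, there are oracle lower bounds for parallel sampling \citep{AGR24,ZWS25,Dog26} and for finding a hidden mode \citep{GLR18}. These withhold the description of the target from the algorithm. For explicit models, \citet{Ten95} and \citet{MG96} show that following a chain through a \textit{prescribed} sequence of random choices is P-complete. That leaves open the possibility of reaching the same distribution by another route.

\subsection{Our Contributions}

Under standard complexity assumptions, we answer both questions in the negative for explicit Ising models with $O(n\log n)$ mixing. Both answers come from one unconditional result, Theorem~\ref{thm:main}. It takes a random walk that is described by circuits and has an inverse-polynomial spectral gap, and produces an Ising model of polynomial size. The Gibbs sampler of this model mixes from every start as quickly as it would for independent spins, up to an absolute constant. A circuit of logarithmic depth reads a stationary sample of the walk from the spins, and the partition function is a known multiple of the number of states of the walk, up to a small error.

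The first consequence is that estimating a magnetization in such models is complete for randomized polynomial time (Theorem~\ref{thm:complete}). Thus the question of Liu and Yin has a negative answer in general, unless all of P can be parallelized. The second is that the weighting step of a partitioning method can be intractable when every other step is perfect (Theorem~\ref{thm:weights}).

Ising models are already known to be universal \textit{in equilibrium} \citep{DC16,RD26}. Those results do not control mixing, which is our main concern. Computation by a diffusing clock goes back to \citet{Ben82} and \citet{Fey86}, and quadratic penalties with slack variables are standard \citep{Luc14}. We add a clock that recovers from every corrupted state, and a way of fitting polynomially many sweeps of one model into a single sweep of another.

\section{Intuition Behind the Construction}

An \textit{Ising model} is a distribution $\pi(x)=e^{-H(x)}/Z$ on $\{0,1\}^n$, where $H$ is a polynomial of degree at most two. We write $\|H\|$ for the sum of the absolute values of the coefficients of its multilinear form. The \textit{Gibbs sampler} picks a uniformly random spin and redraws it from its conditional distribution, and a \textit{sweep} is $n$ such steps. Let $d(t)$ be the largest total variation distance from $\pi$ after $t$ steps, over all starting states. We call the model \textit{$C$-fast} if
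\begin{equation}\label{eq:fast}
d(t)\le\delta\qquad\text{whenever } 0<\delta<1 \text{ and } t\ge Cn\log(n/\delta).
\end{equation}
This is the order of mixing of independent spins, usually called optimal mixing. Letting $\delta\to0$ shows that the spectral gap is at least $1-e^{-1/(Cn)}$.

We wish to hide a long sequential computation in a fast model. Padding a slow model with independent spins does not help, because the number of sweeps it needs is unchanged. Instead we use variables that move much faster than any single spin.

\begin{example}[A Fast Bit]\label{ex:fast}
Take a block of $2s-1$ spins, let $M$ be the number of ones minus $(s-1)$, and let $H=\Lambda M(M-1)$ with $\Lambda$ large. Then $M$ stays in $\{0,1\}$. In either state, any of $s$ spins can flip to change it. So $M$ is a bit that is updated about $s$ times per sweep. Since $M$ is linear in the spins, pairwise interactions between such bits are pairwise interactions between spins.
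\end{example}

\begin{example}[A Frozen Block]\label{ex:frozen}
Add a field $\theta M$ with $1\ll\theta\ll\Lambda$. The bit $M$ quickly settles at $0$. But the block can forget \textit{which} spins are ones only when $M$ changes, so it now needs at least of order $e^{\theta}$ sweeps to mix.
\end{example}

Example~\ref{ex:frozen} shows the difficulty. A reliable computation needs bits that almost never take the wrong value, whereas the speedup in Example~\ref{ex:fast} needs every bit to flip at a constant fraction of its updates. The model must also be pairwise, and none of its exponentially many invalid states may trap the chain. The next section meets all of these requirements.

\section{Methods}\label{sec:methods}

The input is a \textit{walk}. It consists of a set $S\subseteq\{0,1\}^a$ containing the zero string, involutions $\Phi_r:S\to S$ indexed by $r\in\{0,1\}^b$, and a function $g$ from $S$ to bit strings. We require $a\ge1$ and that $\Phi_0$ is the identity. A step moves from $y$ to $\Phi_r(y)$ for uniform $r$, so the uniform distribution on $S$ is reversible.

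The maps $\one_S$, $g$ and $(r,y)\mapsto\Phi_r(y)$ are given by Boolean circuits, with gates listed in order of evaluation. After inserting copy gates, all fan-ins and fan-outs are at most two, and the outputs are distinct gates listed last. Algorithm~\ref{alg} summarizes the construction. Throughout, $0<\eta<1/10$ is an error parameter.

\begin{algorithm}[h]
\SetKwInOut{Input}{input}\SetKwInOut{Output}{output}
\Input{a walk $(S,\Phi,g)$, an error $\eta$, a block size $s$}
\Output{an Ising energy $H$}
Encode the walk as a local energy $U$ (Section~\ref{sec:tracks})\;
Replace each bit by the majority of three bits (Section~\ref{sec:maj})\;
Add slack bits to obtain a quadratic energy $H_3$ (Section~\ref{sec:slack})\;
Replace each bit by a block of $2s-1$ spins (Section~\ref{sec:blocks})\;
\caption{Compiling a Walk}\label{alg}
\end{algorithm}

\subsection{Run the Walk on Two Tracks}\label{sec:tracks}

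The first model has a register $r\in\{0,1\}^b$ and two \textit{tracks}, indexed by $\kappa\in\{0,1\}$, of $L$ \textit{cells} each. A cell is a pair of bits, so there are $m_1=b+4L$ bits in all. The pair $00$ is \textit{blank}, written $\square$, and the other pairs are \textit{filled}. The pair $10$ holds the value $0$. The pairs $01$ and $11$ hold the value $1$, and $11$ is called \textit{spoiled}. Each track contains, in order:
\begin{enumerate}
\item input cells $I_1,\dots,I_a$, for a string $y$;
\item one cell for each gate of $g(y)$ and then of $\one_S(y)$, the last being the \textit{test cell};
\item marker cells $J_1,\dots,J_a$, the last of which has position $\ell$;
\item one cell for each gate of $\Phi_r(y)$, ending with the outputs $O_1,\dots,O_a$.
\end{enumerate}
A superscript indicates the track. We impose the following \textit{rules}: each gate cell holds the value of its gate on its arguments, each test cell holds $1$, each marker holds $0$, and $I_i^\kappa$ holds the same value as $O_i^{1-\kappa}$. A rule is \textit{broken} if all the cells it mentions are filled and it is false. A track has a \textit{gap at $t$} if cell $t\ge2$ is filled and cell $t-1$ is blank. Define
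\begin{align}
E&=\#\{\text{spoiled cells}\}+3L\,\#\{\text{broken rules}\}
 +\sum_{\text{gaps at }t}3(L+1-t)+\sum_{i=1}^a e_i,\label{eq:E}\\
e_i&=\sum_{\kappa}\one\{I_i^\kappa\text{ holds }1,\ J_i^\kappa=O_i^{1-\kappa}=\square\}
 +2\cdot\one\{J_i^0,J_i^1\text{ filled},\ O_i^0=O_i^1=\square\}.\notag
\end{align}
The decreasing cost of a gap pushes it off the end of its track. The terms $e_i$ charge, one bit at a time, for inputs that nothing vouches for and for two tracks that are unrelated.

Say that track $\kappa$ \textit{leads} if its cell $\ell$ is filled and, in addition, either its cell $L$ is filled or cell $1$ of the other track is blank. Let $\chi=0$ if some track leads, and $\chi=1$ otherwise. With $Q=(L+1)^2$, set
\[
U=\beta(E+\chi),\qquad \beta=\lceil\log_2(4m_1Q^2/\eta)\rceil,\qquad \nu_1\propto e^{-U}.
\]
Write $\cM=\{U=0\}$. The \textit{label} of a configuration in $\cM$ is the input of the leading track, taking track $0$ if both lead.

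The energy $U$ is a sum of nonnegative integer-valued terms. We view each term as a function of all the bits of the cells and register entries it mentions. Each term then has between $2$ and $12$ bits, and each bit occurs in $O(1)$ terms.

\subsection{Add Redundancy}\label{sec:maj}

Replace each bit by a triple. For $u\in\{0,1\}^{3m_1}$, let $\maj(u)$ be the string of majorities of the triples, and put $\nu_2(u)=4^{-m_1}\nu_1(\maj(u))$. Half of the time a given bit can now flip without changing the value it helps to store.

\subsection{Make Interactions Pairwise}\label{sec:slack}

Each term $f$ of $U\circ\maj$ is a function of $k$ bits, where $6\le k\le36$. For \textit{every} pattern $\xi\in\{0,1\}^k$, add a group of $k-2$ slack bits with sum $j_{f,\xi}$. Let $\sigma_{f,\xi}$ be the Hamming distance between $\xi$ and the arguments of $f$, which is an affine function of $u$. With $\psi(t)=t(t-1)/2$, define
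\begin{equation}\label{eq:H3}
H_3=\sum_f\sum_\xi\big(\beta'+f(\xi)\big)\,\psi(\sigma_{f,\xi}-j_{f,\xi}-1),
\qquad \nu_3\propto e^{-H_3},
\end{equation}
where $\beta'=70+\lceil\log_2(\#\{\text{terms}\}/\eta)\rceil$. This is a quadratic energy on $m=O(m_1)$ bits. We take it in multilinear form, which has integer coefficients because its values are integers. Including every pattern makes the number of minimizing slack assignments independent of $u$.

\subsection{Speed Up Every Bit}\label{sec:blocks}

Replace bit $i$ of $H_3$ by a block of $2s-1$ spins, and let $M_i$ be the number of ones in the block minus $(s-1)$. The final model has $n=m(2s-1)$ spins and energy
\begin{equation}\label{eq:H}
H(x)=H_3(M_1,\dots,M_m)+\Lambda\sum_{i=1}^m M_i(M_i-1),\qquad \Lambda=s\|H_3\|+n.
\end{equation}
Its \textit{core} is the set of states with $M\in\{0,1\}^m$.

The \textit{read-out} $G(x)$ takes the majority of each block and then of each triple. It returns the values in the output cells of $g$ on track $0$ if that track leads, and on track $1$ otherwise, reading a blank as $0$. It is computed by a circuit of depth $O(\log n)$.

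\section{Applications}

In this section \textit{fast} means $C$-fast, for the absolute constant $C$ of Theorem~\ref{thm:main}. Algorithms are given all the coefficients of the model. Randomized algorithms may fail with probability $1/3$. An RNC algorithm is a randomized algorithm that uses polynomially many processors and polylogarithmic time.

\subsection{Example 1: Can Burn-in Be Parallelized?}

The \textit{magnetization problem} is as follows: given a fast Ising model and a set $V$ of spins, estimate the mean of $\sum_{v\in V}x_v$ to within $1/10$. Naive parallelization solves it with chains of length $O(n\log n)$. Recall that promise-BPP is the class of decision problems, possibly with a promise on the input, that can be solved in randomized polynomial time. It contains P.

\begin{theorem}[Completeness]\label{thm:complete}
Every problem in promise-BPP reduces to the magnetization problem in logarithmic space. Moreover:
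\begin{enumerate}
\item[(a)] The magnetization problem has an RNC algorithm if and only if every problem in promise-BPP has one. The same equivalence holds for deterministic polynomial-time algorithms.
\item[(b)] If an RNC algorithm samples every fast Ising model to within total variation distance $1/4$, then every problem in promise-BPP has an RNC algorithm.
\end{enumerate}
\end{theorem}

Part (b) covers all samplers, including those that use no Markov chain. It also rules out, unless $\mathrm{P}\subseteq\mathrm{RNC}$, a general RNC simulation of one sweep of the Gibbs sampler, since $O(\log n)$ repetitions would give a sampler.

\subsection{Example 2: Is a Perfect Partition Enough?}

For a partition $\Omega=\Omega_0\sqcup\Omega_1$, the estimator of \citet{BPS16} is $\hat w_0\hat\mu_0+\hat w_1\hat\mu_1$. Here $\hat\mu_i$ comes from a chain restricted to $\Omega_i$, and $\hat w_i$ estimates $w_i=\pi(\Omega_i)$. We consider a very favorable case. Call an Ising model on spins $x_0,\dots,x_n$ \textit{perfectly partitioned} if its restrictions to $\Omega_0=\{x_0=0\}$ and $\Omega_1=\{x_0=1\}$ are both fast. By the variational principle, its Gibbs sampler has at most two eigenvalues above $1-c/n$, for an absolute $c>0$.

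We use the symmetric external Diffie--Hellman assumption, which is standard in pairing-based cryptography (see, e.g., \citealp{GS08}).

\begin{assumptions}[SXDH]\label{ass:sxdh}
Given $\lambda$, one can generate in time polynomial in $\lambda$ groups $\mathbb G_1,\mathbb G_2,\mathbb G_T$ of a known prime order $p\ge2^\lambda$, generators $\gamma_1,\gamma_2$ of the first two, and a nondegenerate bilinear map $\mathbb G_1\times\mathbb G_2\to\mathbb G_T$. Elements have unique, efficiently recognizable encodings, and all operations are efficient. Write $[\alpha]_i=\gamma_i^\alpha$. For $i=1,2$ and uniform $\alpha,\alpha'\in\mathbb Z_p$, no randomized polynomial-time algorithm distinguishes $([\alpha]_i,[\alpha']_i,[\alpha\alpha']_i)$ from a uniform triple with non-negligible advantage.
\end{assumptions}

\begin{theorem}[Hardness of Weights]\label{thm:weights}
Under Assumptions~\ref{ass:sxdh}, no randomized polynomial-time algorithm does any one of the following:
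\begin{enumerate}
\item[(a)] estimate $w_0$ to within $1/3$ for every perfectly partitioned Ising model;
\item[(b)] sample every such model to within total variation distance $1/3$;
\item[(c)] estimate $Z$ to within a factor of $n$ for every fast Ising model.
\end{enumerate}
Parts (a) and (b) remain true if the algorithm is given independent exact samples from each of the two restrictions.
\end{theorem}

The obstacle is neither finding the modes nor mixing within them. Guarantees for bridge sampling, tempering or any other way of recombining the parts therefore need a further hypothesis, such as the one on tilted targets in \citet{LS25}.

\section{Convergence and Optimality}

The results of this section and the previous one are proved in the Supplementary Material.

\subsection{Universality}

\begin{assumptions}\label{ass:walk}
The integer $N\ge2$ bounds $2^b$ and the total size of the three circuits, including their inputs. If $|S|>1$, the walk has spectral gap at least $1/N$.
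\end{assumptions}

Any sampler $g$ that uses $a$ random bits fits this setting: take $S=\{0,1\}^a$, and let each $\Phi_r$ flip one bit or do nothing. So does any Metropolis chain with circuit-computable integer weights and an inverse-polynomial gap, whose proposals are drawn uniformly from polynomially many computable involutions (Section~\ref{app:main}).

\begin{theorem}[Universality of Optimal Mixing]\label{thm:main}
There is an absolute constant $C\ge12$ with the following property. Let Assumptions~\ref{ass:walk} hold and let $0<\epsilon<1/2$. From the circuits, with $N$ and $\lceil1/\epsilon\rceil$ given in unary, one can construct in logarithmic space an Ising model $\pi\propto e^{-H}$ with integer coefficients and a read-out circuit $G$ of depth $O(\log n)$. They satisfy $n,\|H\|\le(N/\epsilon)^C$ and:
\begin{enumerate}
\item[(i)] The model is $C$-fast.
\item[(ii)] If $X\sim\pi$ and $Y$ is uniform on $S$, the laws of $G(X)$ and $g(Y)$ are within total variation distance $\epsilon$.
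\item[(iii)] $Z_0|S|\le Z\le e^\epsilon Z_0|S|$, where $Z_0$ is the explicit number \eqref{eq:Z0}.
\end{enumerate}
\end{theorem}

The theorem follows from three propositions. For a distribution $\nu$ on the vertices of a graph, put
\[
\cE_\nu(F)=\sum_{\text{edges }\{z,z'\}}\min\{\nu(z),\nu(z')\}\,(F(z)-F(z'))^2,
\]
and let $\tau(\nu)$ be the least constant such that $\Var_\nu(F)\le\tau(\nu)\cE_\nu(F)$ for all $F$. Edges are single bit flips unless stated otherwise. If $z^i$ denotes $z$ with bit $i$ flipped, a Gibbs update of that bit flips it with probability $\rho_i(z)=\nu(z^i)/(\nu(z)+\nu(z^i))$. We call $\min_i\nu(\rho_i)$ the \textit{mobility} of $\nu$. Below, ``polynomial'' means bounded by a fixed power of $N/\eta$.

\begin{proposition}[Tracks]\label{prop:tracks}
The labels of $\cM$ lie in $S$, and each $y\in S$ is the label of exactly $A=2^b(4L-2\ell+1)$ configurations. Moreover $\sum_{\omega\notin\cM}e^{-U(\omega)}\le\eta|\cM|$, and $\tau(\nu_1)$ is polynomial.
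\end{proposition}

\begin{proposition}[Mobility]\label{prop:mobile}
For the explicit number $D$ in \eqref{eq:D} and every $u$, the sum of $e^{-H_3}$ over the slack bits lies between $De^{-U(\maj(u))}$ and $e^\eta De^{-U(\maj(u))}$. Moreover $\tau(\nu_3)$ is polynomial, and the mobility of $\nu_3$ is at least an absolute positive constant.
\end{proposition}

\begin{proposition}[Speedup]\label{prop:speed}
For every $0<\rho\le1$ there is a constant $C_\rho$ such that the following holds. Let $\nu\propto e^{-H_3}$ be any Ising model on $m$ bits with mobility at least $\rho$. Suppose $\|H_3\|\le B$ and $\tau(\nu)\le\tau$, where $B,\tau\ge1$. If $s\ge C_\rho(m\tau B)^2$, then the model \eqref{eq:H} is $C_\rho$-fast, and its total weight outside the core is at most $e^{-n}$ times its weight inside.
\end{proposition}

\subsection{Scope of the Results}

Two features of the construction cannot be dropped. First, the degrees must be unbounded, unless $\mathrm{P}\subseteq\mathrm{RNC}$. A model of bounded degree has a bounded influence matrix, so the algorithm of \citet{LY22} samples it in RNC if it is fast. Second, the read-out cannot simply be a list of spins. The spectral gap of a fast model gives $\Var_\pi(\sum_{v\in V}x_v)=O(|V|)$, so no marginal is close to many copies of one fair bit.

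Our couplings are polynomially large, and we have not tried to reduce the polynomial or the constants. We do not know whether Theorem~\ref{thm:complete} holds with bounded couplings, or whether Theorem~\ref{thm:weights}(c) holds with bounded degrees. These are worst-case results, and they are consistent with the gains that partitioning gives on structured targets.

\appendix
\section*{SUPPLEMENTARY MATERIAL}

\section{Tools}

We use four standard facts.
\begin{enumerate}
\item[(F1)] For a product measure on a product of graphs, $\tau$ is the largest value of $\tau$ among the factors.
\item[(F2)] If $R^{-1}\le\nu/\nu'\le R$, then $\tau(\nu)\le R^2\tau(\nu')$.
\item[(F3)] Suppose there are $R$ states, and each has a path to one fixed state along which $\nu$ never decreases. Then $\tau(\nu)\le R^2$, by Cauchy--Schwarz along these paths.
\item[(F4)] If $d(T)\le\frac12n^{-1/4}$ for some $T\le C'n\log n$, then the model is $4C'$-fast. This follows from $d(jT)\le(2d(T))^j$ \citep[Chapter 4]{LP17}.
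\end{enumerate}
We also need a simple form of the decomposition bounds of \citet{MR02} and \citet{JSTV04}.

\begin{lemma}\label{lem:dec}
Let $\nu$ be a distribution on a graph of maximum degree $\Delta$. Partition the vertices into parts on each of which the conditional distribution has $\tau\le\tau_1$. Suppose $\Var_\nu(F)\le\tau_2\cE_\nu(F)$ for every $F$ that is constant on each part. Then $\tau(\nu)\le\tau_1+2\tau_2(1+2\Delta\tau_1)$.
\end{lemma}

\begin{proof}
Let $\bar F$ be the conditional expectation of $F$ given the part. Then $\nu((F-\bar F)^2)\le\tau_1\cE_\nu(F)$, and
\[
\cE_\nu(\bar F)\le2\cE_\nu(F)+2\cE_\nu(F-\bar F)\le2\cE_\nu(F)+4\Delta\,\nu((F-\bar F)^2).
\]
Now use $\Var_\nu(F)=\nu((F-\bar F)^2)+\Var_\nu(\bar F)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:tracks}}

Call a configuration \textit{legal} if it has no spoiled cell, broken rule or gap. The filled cells of track $\kappa$ then form an initial segment, whose length $t_\kappa$ we call its \textit{height}. A legal configuration is determined by $r$, the two heights and the values of the filled input cells.

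\paragraph{Step 1: the ground states.}
A legal configuration with a leading track has every $e_i=0$. Indeed, the markers of that track are filled, and either its outputs are filled or the other track is empty. So $\cM$ consists of the legal configurations whose heights lie on the lattice path
\begin{equation}\label{eq:path}
(\ell,0)\to(L,0)\to(L,L)\to(0,L)\to(0,\ell).
\end{equation}
This path has $4L-2\ell+1$ points. The test cell forces the label $y$ to lie in $S$. The filled inputs of the other track must agree with $\Phi_r(y)$. Since $\Phi_r(y)\in S$ and $\Phi_r(\Phi_r(y))=y$, that track can be filled to any height without breaking a rule. Hence each choice of $y\in S$, $r$ and a point of \eqref{eq:path} gives exactly one configuration. This proves the formula for $A$.

Let $\cM_y$ be the set of configurations with label $y$. Moving along \eqref{eq:path} uses single bit flips. It changes the label only on leaving $(L,L)$, where $y$ becomes $\Phi_r(y)$. At either end no filled gate reads $r$, so $r$ can be changed freely. Since $\Phi_0$ is the identity, $\cM_y$ is connected. Also, an edge joins $\cM_y$ to $\cM_{\Phi_r(y)}$ whenever these sets differ. Apply Lemma~\ref{lem:dec} with $\tau_1=A^2$, from (F3), and $\tau_2=AN$, from Assumptions~\ref{ass:walk}. We find that $\tau_{\cM}:=\tau(\mathrm{Unif}(\cM))$ is polynomial.

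\paragraph{Step 2: illegal configurations have a downhill move.}
Note that $0\le e_i\le2$, and that each cell occurs in at most one $e_i$. Blanking a cell never breaks a rule.

If some cell is spoiled, changing it to $01$ lowers $E$ by $1$. Otherwise, if a rule is broken, blank one of its cells. This changes $E$ by at most $-3L+3(L-1)+2=-1$. Otherwise there is a gap at some $t$, and we blank cell $t$. This changes $E$ by at most $-3(L+1-t)+3(L-t)+2=-1$. Fix one such move for each illegal configuration, and call it the \textit{leg} of that configuration.

\paragraph{Step 3: legal configurations have a path that never goes uphill.}
Let $\omega$ be legal with $t_0\ge t_1$. If $t_1>t_0$, exchange the roles of the tracks. First blank track $1$, working backwards from its last filled cell. If the test cell of track $0$ is filled, then fill any missing markers in order. If it is not, blank track $0$ backwards and refill it to height $\ell$ with the zero string as input. Every configuration visited is legal, and the last lies in $\cM$.

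Only the terms $e_i$ can change along the way, and none increases:
\begin{itemize}
\item When $O_i^1$ is blanked, $J_i^0$ and $O_i^0$ are filled, so $e_i$ stays $0$.
\item When $J_i^1$ is blanked, $J_i^0$ is filled and $O_i^1$ is blank. If $O_i^0$ is filled then $e_i$ stays $0$. Otherwise $e_i$ falls from $2$ to at most $1$.
\item When $I_i^\kappa$ is blanked, $e_i$ falls if the cell held $1$ and $O_i^{1-\kappa}$ is blank. Otherwise it is unchanged.
\item With track $1$ empty, filling a marker or writing an input $0$ cannot raise $e_i$.
\end{itemize}
The \textit{leg} of $\omega$ is this path, stopped as soon as $E$ drops or $\cM$ is reached. It has at most $3L$ steps, and none if $\omega\in\cM$.

We claim that for every $\omega'$,
\begin{equation}\label{eq:few}
\#\{\omega:\ \omega'\text{ lies on the leg of }\omega,\ E(\omega)=E(\omega')\}\le Q.
\end{equation}
If $\omega'$ is illegal, the only such $\omega$ is $\omega'$. Otherwise $\omega$ is legal, and we recover it from $\omega'$ and the two heights of $\omega$. The register $r$ is unchanged. Suppose an input $I_i^\kappa$ was blanked without a drop. If $O_i^{1-\kappa}$ was filled at that time, it held the same value, and it is still filled in $\omega'$. If it was blank, it is still blank, and the input held $0$. A refilled input is of the second kind and again holds $0$. Thus each filled input of $\omega$ has its value in $\omega'$ if it is filled there, otherwise the value of $O_i^{1-\kappa}$ in $\omega'$ if that is filled, and otherwise the value $0$. This proves \eqref{eq:few}.

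\paragraph{Step 4: congestion.}
We now use canonical paths \citep{Sin92}. Concatenate legs until $\cM$ is reached. This gives each $\omega$ a \textit{route}, ending at some $\phi(\omega)\in\cM$. Every leg except possibly the last lowers the integer $E$, so all routes have length at most some polynomial $R$.

Each configuration has $m_1$ neighbors. By \eqref{eq:few} and induction, at most $Q(m_1Q)^j$ routes visit a given $\omega'$ after exactly $j$ drops. Their starting points have $E\ge E(\omega')+j$. Put $\beta_0=\log(2m_1Q)$. Summing a geometric series gives, for every $\theta\ge\beta_0$,
\begin{equation}\label{eq:cong}
\sum_{\omega:\ \omega'\text{ on the route of }\omega}e^{-\theta E(\omega)}\le2Q\,e^{-\theta E(\omega')}.
\end{equation}
Outside $\cM$ we have $E+\chi\ge1$. Summing \eqref{eq:cong} over $\omega'\in\cM$ therefore gives
\[
\sum_{\omega\notin\cM}e^{-U(\omega)}\le e^{-(\beta-\beta_0)}\sum_\omega e^{-\beta_0E(\omega)}
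\le4m_1Q^2e^{-\beta}|\cM|\le\eta|\cM|.
\]

Finally let $\nu'\propto e^{-\beta E}$, and let $\mu$ be the average of $F$ over $\cM$. Then
\[
\Var_{\nu'}(F)\le2\sum_\omega\nu'(\omega)\big(F(\omega)-F(\phi(\omega))\big)^2
+2\sum_\omega\nu'(\omega)\big(F(\phi(\omega))-\mu\big)^2.
\]
For the first sum, erase loops from the routes and apply Cauchy--Schwarz. Since $\nu'$ never decreases along a route, \eqref{eq:cong} bounds this sum by $4QR\,\cE_{\nu'}(F)$. Since $\nu'$ is constant on $\cM$, \eqref{eq:cong} bounds the second sum by $2Q\tau_{\cM}\cE_{\nu'}(F)$. So $\tau(\nu')$ is polynomial. The ratio $\nu_1/\nu'$ lies in $[e^{-\beta},e^\beta]$ and $e^\beta$ is polynomial, so (F2) completes the proof. \qed

\section{Proof of Proposition~\ref{prop:mobile}}

Here $c>0$ denotes an absolute constant that may change from line to line.

\paragraph{The marginal.}
Given $u$, the slack groups are independent. Consider one group, write $\sigma=\sigma_{f,\xi}$, and recall that $0\le j\le k-2$. If $\sigma\ge1$, its minimum energy is $0$, attained when $j\in\{\sigma-2,\sigma-1\}$. The number of minimizers is
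\[
\binom{k-2}{\sigma-2}+\binom{k-2}{\sigma-1}=\binom{k-1}{\sigma-1}.
\]
If $\sigma=0$, the unique minimizer has $j=0$ and energy $\beta'+f(\xi)$. In both cases every other assignment costs at least $\beta'$ more.

Whatever $u$ is, exactly $\binom k\sigma$ patterns are at distance $\sigma$, and the pattern at distance $0$ is the actual argument of $f$. So the assignments that minimize every group contribute exactly $De^{-U(\maj(u))}$, where
\begin{equation}\label{eq:D}
D=\prod_f\Bigg(e^{-\beta'}\prod_{\sigma=1}^{k_f}\binom{k_f-1}{\sigma-1}^{\binom{k_f}{\sigma}}\Bigg)
\end{equation}
and $k_f$ is the number of arguments of $f$. Each term has at most $2^{36}$ groups, each with at most $2^{34}$ assignments. The remaining assignments thus multiply the total by at most $\exp(2^{70}\,\#\{\text{terms}\}\,e^{-\beta'})\le e^\eta$. In particular, the marginal $\bar\nu$ of $u$ under $\nu_3$ is within a factor $e^\eta$ of $\nu_2$.

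\paragraph{The value of $\tau$.}
First partition $\{0,1\}^{3m_1}$ according to $\maj(u)$. On each part, $\nu_2$ is uniform on a product of four-vertex stars, so $\tau_1=O(1)$. The parts over adjacent $\omega,\omega'$ are joined by $6\cdot4^{m_1-1}$ edges, each of weight $4^{-m_1}\min\{\nu_1(\omega),\nu_1(\omega')\}$. Lemma~\ref{lem:dec} applies with $\tau_2=\tau(\nu_1)$, so $\tau(\nu_2)$ is polynomial. By (F2), so is $\tau(\bar\nu)$.

Next partition the states of $\nu_3$ according to $u$. The energy of a slack group is convex in $j$. Its minimizers form either one vertex or two adjacent levels of a cube, and so are connected. By (F3) and (F1), $\tau_1=O(1)$, however large the coefficients are.

Flipping a bit of $u$ affects $O(1)$ groups, and changes $\sigma$ by one in each. The values $\sigma$ and $\sigma+1$ share a minimizer, namely any assignment with $j=\max\{\sigma-1,0\}$. Every minimizer has conditional probability at least $2^{-34}$. Hence, summing over slack assignments $\zeta$,
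\begin{equation}\label{eq:overlap}
\sum_\zeta\min\{\nu_3(u,\zeta),\nu_3(u^i,\zeta)\}\ge c\,\min\{\bar\nu(u),\bar\nu(u^i)\}.
\end{equation}
Lemma~\ref{lem:dec} applies with $\tau_2=\tau(\bar\nu)/c$, so $\tau(\nu_3)$ is polynomial.

\paragraph{Mobility.}
We have $\nu_3(\rho_i)\ge\frac12\sum_z\min\{\nu_3(z),\nu_3(z^i)\}$, so it suffices to bound this sum below. Under $\nu_2$, given the majorities, the triples are independent and each is uniform on four strings.

Suppose $i$ is a bit of $u$. With $\nu_2$-probability $1/2$ the other two bits of its triple agree, and then $\nu_2(u^i)=\nu_2(u)$. Summing \eqref{eq:overlap} over these $u$ gives a lower bound $c$.

Suppose $i$ is a slack bit of the group $(f,\xi)$. Given the majorities, each of the $k/3$ triples of $f$ is at distance $1$ or $2$ from its part of $\xi$ with probability $3/4$. So with $\bar\nu$-probability at least $c$,
\[
2\le k/3\le\sigma_{f,\xi}\le2k/3\le k-1.
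\]
The minimizers of the group then form two adjacent levels. These contain an edge in direction $i$, and both of its ends have conditional probability at least $2^{-34}$. This again gives a lower bound $c$. \qed

\section{Proof of Proposition~\ref{prop:speed}}

Let $d_i\le s$ be the distance from $M_i$ to $\{0,1\}$, so that $M_i(M_i-1)=d_i(d_i+1)$. Call a spin flip \textit{outward} if it increases some $d_i$ and \textit{inward} if it decreases one. Any flip changes $H_3(M)$ by at most $s\|H_3\|$. An outward flip therefore raises $H$ by at least $2\Lambda-s\|H_3\|\ge2n$. Each of the at most $2^n$ states outside the core thus has weight at most $e^{-2n}$ times that of some core state. This proves the last assertion of the proposition. Under $\pi$ conditioned on the core, $M$ has law $\nu$, and the spins are uniform given $M$.

Put $T=\lceil4\rho^{-1}n\log n\rceil$. We run the chain from an arbitrary state for $5n+T$ steps, suppressing outward flips. The suppression changes the trajectory with probability at most $(5n+T)e^{-2n}$.

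\paragraph{The first $4n$ steps: entering the core.}
If $d_i>0$, at least $s$ spins of block $i$ have an inward flip, and each is flipped with probability at least $1/2$ when chosen. So $d_i$ decreases with probability at least $s/(2n)$ at each step. By a Chernoff bound, the chain is in the core after $4n$ steps except with probability $me^{-s/4}$. It then stays there.

\paragraph{The next $n$ steps: mixing $M$.}
In the core, exactly $s$ spins of block $i$ can change $M_i$ to $1-M_i$. So $M$ is itself a Markov chain, which flips bit $i$ with probability $(s/n)\rho_i(M)$. This is a lazy Gibbs sampler for $\nu$. Its spectrum is nonnegative and its gap is at least $\gamma=s/(2n\tau)$. Since $\min\nu\ge e^{-m-2B}$, after $n$ steps the law of $M$ is within $e^{m+2B-s/(2\tau)}$ of $\nu$. At this cost in total variation, we assume from now on that $M$ is stationary.

\paragraph{The last $T$ steps: mixing within blocks.}
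Let $N_i$ be the number of flips of $M_i$ during these steps. Its mean is at least $\rho Ts/n\ge4s\log n$. Write $R_i=(s/n)\sum_{t<T}\rho_i(M(t))$. Then $N_i-R_i$ is a sum of martingale differences and has variance at most $Ts/n$. The spectral gap gives $\Var(R_i)\le(s/n)^2\,2T/\gamma=4\tau Ts/n$. Hence $\Var(N_i)\le10\tau Ts/n$. By Chebyshev's inequality,
\begin{equation}\label{eq:flips}
\mathbb P\big[N_i<2s\log n\text{ for some }i\big]\le\frac{40\,m\tau}{\rho^2s}.
\end{equation}

Condition on the trajectory of $M$ during these steps. At each flip of $M_i$, the spin that changes is uniform among the $s$ eligible ones. Run a second copy along the same trajectory, with spins initially uniform given $M$. Its spins remain uniform given $M$, so its final law is $\pi$ conditioned on the core.

Suppose that in block $i$ each copy has $q$ ones that the other lacks. Then $s-q$ eligible spins are common to both. Couple the choices so that both copies flip the same common spin, or else each flips a spin at which they disagree. The second case has probability $q/s$ and lowers $q$ by one. So the expected final value of $q$ is at most $s(1-1/s)^{N_i}$. Outside the event in \eqref{eq:flips} this is at most $s/n^2$, and the two copies end in different states with probability at most $ms/n^2\le1/n$.

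\paragraph{Conclusion.}
Collecting the errors,
\[
d(5n+T)\le(5n+T)e^{-2n}+me^{-s/4}+e^{m+2B-s/(2\tau)}+\frac{40\,m\tau}{\rho^2s}+\frac1n+e^{-n}.
\]
If $s\ge C_\rho(m\tau B)^2$ with $C_\rho$ large, this is at most $\frac12s^{-1/2}$. Since $n\le2ms\le s^2$, it is at most $\frac12n^{-1/4}$. Now apply (F4). \qed

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

Take $\eta=1/(10\lceil1/\epsilon\rceil)$. By Proposition~\ref{prop:mobile}, the mobility of $\nu_3$ is at least an absolute constant, and $m$, $\|H_3\|$ and $\tau(\nu_3)$ are polynomial. So Proposition~\ref{prop:speed} applies when $s$ is a large enough fixed power of $N/\eta$. We may also assume $se^{-n}\le\eta$. This gives (i) and the size bounds. Every stage of Algorithm~\ref{alg} is a local substitution involving polynomially bounded integers, so it runs in logarithmic space.

The three propositions show that the track configuration decoded from $X\sim\pi$ is within total variation distance $4\eta$ of the uniform distribution on $\cM$. Under that distribution the label is uniform on $S$, and the read-out is $g$ of the label. This gives (ii).

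Each value of $M$ in the core corresponds to $\binom{2s-1}{s}^m$ spin states, and each value of $\maj(u)$ to $4^{m_1}$ strings $u$. Put
\begin{equation}\label{eq:Z0}
Z_0=\binom{2s-1}{s}^m\,4^{m_1}DA.
\end{equation}
The three propositions give $1\le Z/(Z_0|S|)\le(1+\eta)e^\eta(1+e^{-n})\le e^\epsilon$, which is (iii). \qed

\paragraph{Metropolis chains.}
Consider a target with integer weights $W(y)\ge0$ and $W(0)>0$, and proposals drawn uniformly from a list of involutions. Let $S=\{(y,j):0\le j<W(y)\}$, with $j$ in binary. A move applies one of the involutions to $y$ or flips one bit of $j$, and does nothing if the result would leave $S$. These moves are involutions of $S$, and we pad the list with identities. The uniform distribution on $S$ projects to the target, and $|S|=\sum_yW(y)$.

Partition $S$ according to $y$. Each part is spanned by a cube with at most one extra neighbor attached to each vertex, so $\tau_1=O(1)$. Neighboring parts are joined by $\min\{W(y),W(y')\}$ edges, which are the Metropolis weights. By Lemma~\ref{lem:dec}, applied to the graph of these moves, the walk has an inverse-polynomial gap whenever the Metropolis chain does.

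\section{Proof of Theorem~\ref{thm:complete}}

Take a problem in promise-BPP and an algorithm for it with error at most $0.01$. Given an input, the usual tableau construction \citep{Lad75} produces in logarithmic space a circuit $g$ mapping the random bits to the answer. Apply Theorem~\ref{thm:main} to the bit-flipping walk on $S=\{0,1\}^a$, with $\epsilon=0.001$. Then $\pi(G=1)$ exceeds $0.98$ on yes-instances and is below $0.02$ on no-instances. One sample at distance $1/4$ from $\pi$ gives the right answer with probability more than $2/3$. Since logarithmic-space computations have polylogarithmic depth, this proves (b).

For the reduction to magnetization, consider the output cell of $g$ on track $0$, and let $\omega_*$ be its second bit. This bit equals $1$ exactly when the cell holds $1$. Put $\alpha=\mathbb P[g(Y)=1]$. Under the uniform distribution on $\cM$, the cell is filled with probability at least $1/2$. Given $r$ and heights for which it is filled, the input of track $0$ is uniform on $S$. Hence $\alpha/2\le\mathbb P[\omega_*=1]\le\alpha$.

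Given $\omega_*$, each bit of its triple has mean $\frac14+\frac12\omega_*$. Let $V$ be the block of one such bit $i$, so that $\sum_{v\in V}x_v=M_i+s-1$. Passing from the uniform distribution on $\cM$ to $\pi$ changes the mean of $M_i$ by at most $\epsilon$. It follows that $\pi(M_i)\ge0.49$ on yes-instances and $\pi(M_i)\le0.26$ on no-instances. An estimate with error $1/10$ decides between them. This proves the reduction and the forward implications in (a).

Conversely, consider deciding whether the magnetization is at least $\theta+1/40$ or at most $\theta-1/40$. This problem is in promise-BPP, by averaging $O(n^2)$ independent runs of length $O(n\log n)$. Solving it in parallel for all multiples $\theta$ of $1/40$ in $[-1,n+1]$, with the error probability reduced by repetition, determines the magnetization to within $1/10$. \qed

\section{Proof of Theorem~\ref{thm:weights}}

We first give a walk on a set of hidden size. Hiding orthogonal subspaces in the two source groups of a pairing is a known cryptographic device; see, e.g., \citet{BKKV10}.

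\paragraph{Two indistinguishable instances.}
Choose $(u,v)$ uniformly among pairs of nonzero vectors in $\mathbb Z_p^3$ with $u\cdot v=0$. An instance is $([u]_1,[u']_1,[v]_2,[v']_2)$, where $u'$ and $v'$ are drawn independently and uniformly from the following subspaces.
\[
\begin{array}{c|cc}
 & u' & v'\\ \hline
\text{small} & \operatorname{span}(u) & u^\perp\\
\text{hybrid} & \operatorname{span}(u) & \operatorname{span}(v)\\
\text{large} & v^\perp & \operatorname{span}(v)
\end{array}
\]
Given a challenge $([\alpha]_1,[\alpha']_1,[\alpha'']_1)$, choose $v\neq0$, $v'\in\operatorname{span}(v)$ and an ordered basis $(b_1,b_2)$ of $v^\perp$ uniformly. We can compute $[u]_1$ and $[u']_1$ for $u=b_1+\alpha b_2$ and $u'=\alpha'b_1+\alpha''b_2$. The instance is hybrid if $\alpha''=\alpha\alpha'$, and large if $\alpha''$ is uniform. The symmetric argument in $\mathbb G_2$ compares hybrid with small. By Assumptions~\ref{ass:sxdh}, small and large instances are indistinguishable.

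\paragraph{The walk.}
Let $S=\{[y]_1:y\in\mathbb Z_p^3,\ y\cdot v=y\cdot v'=0\}$. Membership can be tested with the bilinear map. We shift the binary encoding so that the identity element is the zero string. In both the small and the large case, with probability $1-1/p$, the set $S$ is the group generated by $[u]_1$ and $[u']_1$. Its size is then $p$ in the small case and $p^2$ in the large case. We work on this event and write $S$ additively.

Use the involutions $y\mapsto z-y$, where $z$ is $0$, $2^ju$ or $2^ju'$ for $0\le j<\log_2p$, padded with identities. Every translation of $S$ is a composition of at most $R=4\lceil\log_2p\rceil$ of them. With norms taken in $L^2(\mathrm{Unif}(S))$,
\[
2\Var(F)=\frac1{|S|}\sum_{z\in S}\|F(\cdot+z)-F\|^2\le R^2\sum_r\|F\circ\Phi_r-F\|^2.
\]
So the gap is at least $2^{-b}R^{-2}$, and Assumptions~\ref{ass:walk} hold with $N$ polynomial in $\lambda$.

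Theorem~\ref{thm:main} with $\epsilon=1/4$ gives a fast model $H$, with $n$ polynomial in $\lambda$, for which $Z/Z_0$ is within a factor $2$ of $p$ or of $p^2$. The number $\log Z_0$ can be approximated in polynomial time. An estimate of $Z$ within a factor $n$ would distinguish the two cases. This proves (c).

\paragraph{Adding a second mode.}
Let $\theta$ be an integer within $1$ of $\log(Z_0p^{3/2})$, and define the Ising energy
\[
\widetilde H(x_0,x)=H(x)+x_0\Big((\|H\|+2n)\sum_{i=1}^nx_i-H(0)-\theta\Big).
\]
On $\Omega_0$ this is the fast model $H$, with total weight $Z$. On $\Omega_1$, changing any spin from $0$ to $1$ raises the energy by at least $2n$. So the total weight of $\Omega_1$ is between $e^\theta$ and $(1+e^{-n})e^\theta$. After $T=\lceil2n\log n\rceil$ steps, the Gibbs sampler on $\Omega_1$ is at the zero string except with probability $1/n+Te^{-2n}$. By (F4), this restriction is $12$-fast for large $n$. Thus $\widetilde H$ is perfectly partitioned.

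The ratio $w_0/w_1$ is within a constant factor of $|S|/p^{3/2}$. Hence $w_0=O(p^{-1/2})$ for small instances and $w_0=1-O(p^{-1/2})$ for large ones. Either an estimate of $w_0$ within $1/3$, or the spin $x_0$ of a sample at distance $1/3$ from the target, distinguishes them with constant advantage. This proves (a) and (b).

Finally, by \eqref{eq:fast} the distinguisher can itself sample either restriction in polynomial time with exponentially small error. Exact samples from the restrictions therefore change its advantage negligibly. \qed

\end{document}
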